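\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,mathtools,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{propdefi}[theo]{Proposition/Definition}
\newtheorem{nota}[theo]{Notation}
\theoremstyle{remark}
\newtheorem{clai}[theo]{Claim}
\newtheorem*{rema*}{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\thetheo.\arabic*),itemsep=1ex}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sO}{\mathscr O}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sI}{\mathscr I}
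\newcommand{\sJ}{\mathscr J}
\newcommand{\sK}{\mathscr K}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sT}{\mathscr T}
\newcommand{\sV}{\mathscr V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\ct}{\mathrm c_2}
\newcommand{\Psef}{\overline{\mathrm{Eff}}}
\newcommand{\Mov}{\mathrm{Mov}_1}
\newcommand{\sm}{_{\mathrm{sm}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\en}{en}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Finite generation and the second Chern class]{Finite generation on Calabi--Yau varieties and the second Chern class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the pseudoeffective cone of a Calabi--Yau variety of any dimension is rational polyhedral if the normalized second Chern number tends to infinity at the boundary of the big cone. Given good minimal models, and hence unconditionally for threefolds, the Cox ring is then finitely generated. The converse holds unless some minimal model is fibred by finite quotients of tori.

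The proof rests on an inequality opposite to Miyaoka's: the second Chern number of an indecomposable big divisor is bounded above in terms of its volume, with a constant that depends only on the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an $n$-dimensional projective variety with trivial canonical sheaf and mild singularities, and let $P$ be an ample class on $X$. Miyaoka proved that $\ct(X) \cdot P^{n-2} \ge 0$ \cite{Miy87}. Equality characterizes finite quotients of tori. This was shown for threefolds by Shepherd-Barron and Wilson \cite{SBW94}, for K\"ahler classes on threefolds by Graf and Kirschner \cite{GK20}, and for K\"ahler classes in all dimensions by Claudon, Graf and Guenancia \cite{CGG22}.

These theorems concern classes of positive volume. The hard finiteness questions about $X$ concern classes of volume zero, where the cones of divisors can be round or irrational. Since the work of Wilson \cite{Wil97}, the second Chern class has been expected to govern these classes too. If it is sufficiently positive, the group $\Bir(X)$ is finite, and the cone conjecture of Morrison and Kawamata \cite{Mor93, Kaw97} then predicts rational polyhedral cones. See \cite{OP98, LOP18} for earlier results in this direction. The conjecture was recently proved for rationally connected Calabi--Yau pairs by F.~Xu \cite{FXu26}, assuming good minimal models, but it is open for Calabi--Yau threefolds. In this paper we prove the predicted finiteness directly, in every dimension.

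By a \emph{Calabi--Yau variety} we mean a complex projective variety $X$ of dimension $n \ge 3$ with $\Q$-factorial terminal singularities such that $\omega_X \cong \sO_X$, $\mathrm H^1(X, \sO_X) = 0$, and the tangent sheaf is stable for some polarization. Every compact manifold with holonomy $\mathrm{SU}(n)$ is an example. Let $\cM(X) \subset \mathrm N^1(X)_\R$ be the set of rational classes $P$ that are nef and big on some minimal model $Y$ of $X$. The \emph{energy} of such a class is the scale-invariant number
\[ \en(P) \coloneqq \frac{\ct(Y) \cdot P^{n-2}}{(P^n)^{(n-2)/n}}. \]
If $Y$ is smooth and $P$ is ample, this is a constant times the squared $L^2$-norm of the curvature of the Ricci-flat metric of volume one in $\R_{>0}P$. We say that the energy is \emph{proper} if $\en(P_j) \to \infty$ whenever $P_j \in \cM(X)$ converges to a nonzero class that is not big.

\begin{theo}[Numerical criterion for finite generation] \label{main}
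Let $X$ be a Calabi--Yau variety of dimension $n$ whose energy is proper.
\begin{enumerate}
\item \label{main.1} The pseudoeffective cone $\Psef(X)$ is rational polyhedral.
\item \label{main.2} If $n = 3$, or more generally if good minimal models exist in dimension $n$, then the Cox ring of $X$ is finitely generated. That is, $X$ is a Mori dream space.
\end{enumerate}
\end{theo}

\noindent
For example, the theorem applies if there is a $\delta > 0$ such that $\ct(Y) \cdot P^{n-2} \ge \delta \|P\|^{n-2}$ for all $P \in \cM(X)$. The only obstruction to a converse comes from the torus quotients mentioned above.

\begin{coro}[Characterization of Calabi--Yau Mori dream spaces] \label{char}
Let $X$ be a Calabi--Yau variety of dimension $n$. If $n \ge 4$, assume that good minimal models exist in dimension $n$. Suppose that no minimal model of $X$ has a fibration whose general fibre is birational to the quotient of an abelian variety by a finite group acting freely in codimension two. The following are equivalent:
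\begin{enumerate}
\item \label{char.1} The energy of $X$ is proper.
\item \label{char.2} $X$ is a Mori dream space.
\end{enumerate}
\end{coro}

Theorem~\ref{main} follows from a local statement, which holds for every Calabi--Yau variety. Let $\cN(X)$ be the set of nonzero, non-big limits of sequences of bounded energy in $\cM(X)$. Thus the energy is proper exactly when $\cN(X)$ is empty. Let $\Mov(X) \subset \mathrm N_1(X)_\R$ be the cone of movable curves, that is, the dual of $\Psef(X)$.

\begin{theo}[Cone theorem for the second Chern class] \label{cone}
Let $X$ be a Calabi--Yau variety, and let $0 \ne \gamma \in \Mov(X)$ be positive on $\cN(X)$. Then $\Mov(X)$ is rational polyhedral in a neighborhood of $\gamma$. The face $\gamma^\perp \cap \Psef(X)$ is spanned by finitely many prime divisors and canonical classes of algebraically integrable foliations.
\end{theo}

\begin{rema*}
The existence of good minimal models in all dimensions has been announced in \cite{OAI26}. We keep it as an explicit hypothesis. It is not used in \ref{main.1} or in Theorem~\ref{cone}.
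\end{rema*}

\subsection*{Further problems}

We do not prove the cone conjecture. Our results force non-polyhedral behavior to occur at bounded energy, but they do not construct birational automorphisms there. The remaining problem is one of compactness: are the classes of bounded energy relatively compact modulo $\Bir(X)$ and scaling, at least when $X$ has no fibration by torus quotients? In Section~\ref{sec.conj} we show that a positive answer gives a rational polyhedral fundamental domain for the rational hull of $\Psef(X)$.

\subsection*{Outline of proof of Theorem~\ref{cone}}

Call a big integral divisor $L$ \emph{indecomposable} if $L - Z$ is not big for any $Z$ that is a prime divisor or the canonical class of a nontrivial algebraically integrable foliation. Every big integral class can be reduced to an indecomposable one. A lattice point argument, in the spirit of Looijenga \cite{Loo14}, deduces Theorem~\ref{cone} from the following inequality.

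\begin{theo}[Reverse Miyaoka inequality] \label{reverse}
There is a constant $C_n$, depending only on $n$, such that for every indecomposable divisor $L$ on an $n$-dimensional Calabi--Yau variety, the positive part $P$ of $L$ satisfies $\en(P) \le C_n$.
\end{theo}

To prove it, we may assume by Birkar's boundedness theorem that $\vol(L)$ is large. We then compare the Seshadri constant of $L$ at a generic point with $\vol(L)^{1/n}$. If it is much smaller, the base loci of divisors with high multiplicity at that point form a fibration. We compute the degrees of the sheaves of leading terms and find that the canonical class of this fibration can be subtracted from $L$, which is a contradiction.

Otherwise the sections of $mL$ generate jets of very high order, and we form their Wronskian. Since $\omega_X$ is trivial, this is again a section of a multiple of $L$. Indecomposability bounds its vanishing order along every divisor. It follows that a small twist of the cotangent bundle is nef on a general surface, and this bounds~$\ct$.

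The differentiation method behind the first case is due to Ein, K\"uchle and Lazarsfeld \cite{EKL95} and was developed by Nakamaye \cite{Nak05} and by Ambro and Ito \cite{AI20}. That small Seshadri constants produce fibrations goes back to Nakamaye and to Hwang and Keum \cite{HwK03}. The closest earlier work is that of K.~Xu \cite{KXu26}, who bounds the Picard numbers of Calabi--Yau manifolds using jets along the diagonal and normalized Seshadri constants away from codimension two. Our second case follows the same principle.

\section{Basic conventions and definitions}

Throughout, $X$ is a Calabi--Yau variety of dimension $n$. We fix a norm on $\mathrm N^1(X)_\R$ and write $\Lambda$ for the lattice of classes of integral Weil divisors. Since $\mathrm H^1(X, \sO_X) = 0$, numerical and $\Q$-linear equivalence agree. Exponents $m$ are always sufficiently large and divisible.

A \emph{minimal model} of $X$ is a projective $\Q$-factorial terminal variety $Y$ with trivial canonical sheaf, together with a birational map $X \dashrightarrow Y$. This map is an isomorphism in codimension one, and we use it to identify divisors on $X$ and $Y$. A \emph{fibration} is a surjective morphism with connected fibres onto a normal projective variety of dimension strictly between $0$ and $n$. We say that \emph{good minimal models exist in dimension $n$} if every projective klt pair of dimension at most $n$, with real boundary and pseudoeffective log canonical divisor, has a good minimal model. This is classical for $n \le 3$.

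\begin{defi}[Elementary classes]
Let $f \colon X \dashrightarrow B$ be a dominant rational map with $0 < \dim B < n$, and let $\sF \subset \sT_X$ be the saturated subsheaf of vector fields tangent to its fibres. We call $\sF$ a \emph{nontrivial algebraically integrable foliation} and define $K_\sF$ by $\sO_X(-K_\sF) = \det \sF$. A class in $\Lambda$ is \emph{elementary} if it is the class of a prime divisor or of some $K_\sF$.
\end{defi}

\noindent
Thus a big class $L \in \Lambda$ is indecomposable if and only if $L - Z$ is not big for any elementary $Z$.

We use slopes with respect to a class $\gamma \in \Mov(X)$. The following facts are known.

\begin{theo}[Slopes for movable classes] \label{slopes}
Let $\gamma \in \Mov(X)$.
\begin{enumerate}
\item \label{slopes.1} Torsion-free sheaves on $X$ have Harder--Narasimhan filtrations with respect to $\gamma$, and $\mu_{\max}$ is additive under reflexive tensor products \cite{GKP16}.
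\item \label{slopes.2} Every subsheaf of $\Omega_X^{[1]}$ has non-positive degree with respect to $\gamma$.
\end{enumerate}
\end{theo}

\noindent
For \ref{slopes.2}, recall that on a projective manifold with pseudoeffective canonical class, torsion-free quotients of the cotangent bundle have pseudoeffective determinant \cite{CP19}. Apply this to a resolution of $X$ and use $K_X = 0$.

The conormal sheaf of a foliation $\sF$ has determinant $\sO_X(-K_\sF)$. By \ref{slopes.2} and the stability of $\sT_X$, every elementary class is therefore pseudoeffective and nonzero.

\begin{lemm}[Effectivity] \label{effective}
If good minimal models exist in dimension $n$, then every elementary class has an effective multiple.
\end{lemm}

\begin{proof}
Let $\sF$ be induced by $X \dashrightarrow B$, where we may assume that $\C(B)$ is algebraically closed in $\C(X)$. Weak semistable reduction \cite{AK00} gives a smooth alteration $B_1 \to B$ and a normal projective variety $X_1$ with function field $\C(X) \otimes_{\C(B)} \C(B_1)$, such that $X_1 \to B_1$ is flat with reduced fibres and $g \colon X_1 \to X$ is a morphism. The induced foliation $\sF_1$ has $K_{\sF_1} = K_{X_1/B_1}$. The general fibre has non-negative Kodaira dimension, so it has a good minimal model. Under this hypothesis Kawamata proved $\kappa(K_{X_1/B_1}) \ge 0$ \cite[Theorem~1.1]{Kaw85}.

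Let $E_1 \subset X_1$ be a prime divisor whose image $E \subset X$ is a divisor. We claim that local sections $\xi$ of $\sF$ lift to regular vector fields at the generic point of $E_1$. If $\ord_E$ is trivial on $\C(B)$, then $g$ is \'etale there. Otherwise, pick $h \in \C(B)$ with $\ord_E h \ne 0$. The equation $\xi(h) = 0$ shows that $\xi$ is tangent to $E$, so again it lifts.

A section of $mK_{\sF_1}$ thus gives a rational section of $g^*(mK_\sF)$ whose poles are $g$-exceptional. The push-forward of its divisor is effective and equivalent to $m \deg(g) K_\sF$.
\end{proof}

\section{The second Chern number of a big divisor}

In this section we attach a second Chern number to every big divisor, and we bound it when the volume is bounded. We use the \emph{birational} second Chern class of \cite[Section~5]{GK20}, which is computed on a resolution that is minimal in codimension two. Minimal models are smooth in codimension two, so on them it is the usual second Chern class of the smooth locus.

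\begin{propdefi}[Positive parts] \label{positive}
Let $L$ be a big $\Q$-divisor on $X$. There are a minimal model $Y$, a crepant birational morphism $g \colon Y \to X_L$, and a decomposition
\[ L = P(L) + N(L), \]
where $P(L)$ is the pullback of an ample $\Q$-divisor on $X_L$ and $N(L)$ is effective and $g$-exceptional. The number $\ct(L) \coloneqq \ct(Y) \cdot P(L)^{n-2}$ satisfies
\begin{equation} \label{RR}
h^0(X, mL) = \frac{\vol(L)}{n!}\, m^n + \frac{\ct(L)}{12\,(n-2)!}\, m^{n-2} + O(m^{n-3}).
\end{equation}
In particular, it does not depend on the choice of $Y$.
\end{propdefi}

\begin{proof}
We may assume that $L$ is effective. By \cite{BCHM10}, the klt pair $(X, \eps L)$ has an ample model $X_L$. This variety has canonical singularities and trivial canonical sheaf. Let $Y$ be a $\Q$-factorial terminalization of it. The decomposition is the defining property of an ample model, and $\mathrm H^0(X, mL) = \mathrm H^0(Y, mP(L))$.

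Now apply vanishing on $Y$ and Riemann--Roch on a strong resolution of $Y$. The canonical divisor of the resolution lies over a set of dimension at most $n - 3$. Hence it does not contribute to the first three coefficients, and \eqref{RR} follows.
\end{proof}

The next theorem collects the results quoted at the beginning of the paper. We need it only for Corollary~\ref{char}.

\begin{theo}[Semipositivity and torus quotients] \label{known}
Let $F$ be a projective variety of dimension $d \ge 2$ with terminal singularities and trivial canonical sheaf.
\begin{enumerate}
\item \label{known.1} We have $\ct(F) \cdot D_1 \cdots D_{d-2} \ge 0$ for all nef classes $D_i$ \cite{Miy87}.
\item \label{known.2} If $D$ is a nef and big divisor with $\ct(F) \cdot D^{d-2} = 0$, then the ample model of $D$ is the quotient of an abelian variety by a finite group acting freely in codimension two \cite[Corollary~1.2]{GK20}, \cite{CGG22}.
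\end{enumerate}
\end{theo}

\begin{prop}[Divisors of bounded volume] \label{bounded}
There is a number $v_0 = v_0(n) > 0$ such that $\vol(L) \ge v_0$ for every big $L \in \Lambda$. If moreover $\vol(L) \le v$, then $\ct(L)$ is bounded in terms of $n$ and $v$.
\end{prop}

\begin{proof}
The push-forward $A$ of $L$ to $X_L$ is an ample Weil divisor of the same volume. By \cite[Corollary~1.4]{Bir23}, there is an $a = a(n)$ such that $|aA|$ is birational. Hence $\vol(L) \ge a^{-n}$.

Pick $M \in |aA|$. If $\vol(L) \le v$, the couples $(X_L, \supp M)$ form a bounded family \cite[Corollary~1.6]{Bir23}. So the Cartier index of $M$ is bounded \cite[Lemma~2.24]{Bir19}, and a bounded multiple of $M$ is very ample \cite{Kol93}. Projective varieties of bounded dimension and degree have only finitely many Hilbert polynomials. We conclude by~\eqref{RR}.
\end{proof}

\section{Jets at a generic point} \label{sec.jets}

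Fix a big divisor $L$ on $X$, and a countable algebraically closed field $k \subset \C$ over which $X$ and $L$ are defined. A point of $X$ is \emph{generic} if it lies on no proper subvariety defined over $k$. Any two generic points are conjugate under $\mathrm{Aut}(\C/k)$.

\begin{defi}[Successive minima, \cite{AI20}]
For a generic point $x$ and $s \ge 0$, let $\Bs_x(s)$ be the common zero locus of all sections $\sigma \in \mathrm H^0(X, mL)$ with $\ord_x \sigma > sm$, for all $m$. For $1 \le i \le n$, set
\[ \eps_i = \eps_i(L) \coloneqq \inf \{ s : \codim_x \Bs_x(s) < i \}. \]
\end{defi}

We have $\eps_1 \ge \dots \ge \eps_n > 0$. Nonzero sections of $mL$ vanish at $x$ to order at most $\eps_1 m$, so $\eps_1 \ge \vol(L)^{1/n}$. We need two further properties.

\begin{theo}[\cite{EKL95, Nak05, AI20}] \label{minima}
Let $x$ be a generic point.
\begin{enumerate}
\item \label{minima.1} We have $\eps_1 \cdots \eps_n \le \vol(L)$.
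\item \label{minima.2} If $Z$ is an irreducible component of $\Bs_x(s)$ through $x$, then every $\sigma \in \mathrm H^0(X, mL)$ satisfies $\ord_Z \sigma \ge \ord_x \sigma - sm$.
\end{enumerate}
\end{theo}

\begin{nota}[Leading terms]
Set $V = \mathrm H^0(X, mL)$. On $X\sm$, let $\sV^j \subset V \otimes \sO_X$ be the kernel of the map to the bundle of $(j-1)$-jets of $mL$, with $\sV^0 = V \otimes \sO_X$. Then
\[ \sG_j \coloneqq \sV^j / \sV^{j+1} \subset \Sym^j \Omega^1_X \otimes \sO_X(mL). \]
The fibre of $\sG_j$ at a generic point $x$ is the space $G_j$ of leading terms of degree $j$ of sections in $V$. We regard its elements as polynomials on $T_xX$ and write $G = \bigoplus G_j$, so that $\dim G = \dim V$. The \emph{degree of a polynomial along} a subspace $F \subset T_xX$ is the maximal degree of its restrictions to the translates of $F$.
\end{nota}

\begin{lemm}[Degrees of leading terms] \label{degrees}
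If $v \ne 0$ lies in the tangent cone of $\Bs_x(s)$ at $x$, then every element of $G$ has degree at most $sm$ along $\C v$.
\end{lemm}

\begin{proof}
We first show that $G$ is closed under differentiation. Given $g \in G_j$, choose a local section $y \mapsto \sigma_y$ of $\sV^j$ such that, in coordinates near $x$,
\[ \sigma_y(z) = g_y(z - y) + O(|z - y|^{j+1}), \qquad g_x = g. \]
Its derivative with respect to $y$ in a direction $w$, at $y = x$, is an element of $V$ of the form $-(\partial_w g)(z - x) + O(|z - x|^j)$. Thus $\partial_w g \in G_{j-1}$.

If $j > sm$, then every element of $G_j$ vanishes at $v$. Choose linear coordinates $(z', z_n)$ with $v = (0, 1)$. Suppose that a homogeneous $g \in G$ contains a monomial $(z')^a z_n^j$ with $j > sm$. Then $\partial_{z'}^a g$ lies in $G_j$ and does not vanish at $v$, a contradiction.
\end{proof}

\begin{lemm}[Gaps give fibrations] \label{gap}
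Assume that $\eps_i > 6 \eps_{i+1}$ for some $1 \le i < n$. Then there is an algebraically integrable foliation $\sF$ of rank $n - i$ with the following property. At a generic point $x$, the space $\sF_x$ has a basis $v_{i+1}, \dots, v_n$ such that every element of $G$ has degree at most $2 \eps_j m$ along $\C v_j$.
\end{lemm}

\begin{proof}
Set $s = 2 \eps_{i+1}$. Both $\Bs_x(s)$ and $\Bs_x(3s)$ have codimension $i$ at $x$. So they have a common irreducible component $Z$ of codimension $i$ through $x$. A very general point $y \in Z$ is generic in $X$, and near $y$ the set $\Bs_x(3s)$ is smooth and equal to $Z$.

By \ref{minima.2}, a section with $\ord_x \sigma > 3sm$ has $\ord_y \sigma > sm$. Hence $\Bs_y(s) \subset \Bs_x(3s)$. Comparing dimensions, we get $\Bs_y(s) = Z$ near $y$.

By conjugation, for every generic $x$ the set $\Bs_x(s)$ is smooth at $x$. Its unique component $Z_x$ through $x$ is defined over $k(x)$, and $Z_y = Z_x$ for very general $y \in Z_x$. Therefore $x \mapsto [Z_x]$ is a rational map to the Chow variety whose fibre through $x$ is $Z_x$. Let $\sF$ be the induced foliation.

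For $j > i$, the tangent cone of $\Bs_x(2\eps_j)$ has dimension at least $n - j + 1$ and lies in $T_x Z_x = \sF_x$. Choose linearly independent vectors $v_n, v_{n-1}, \dots, v_{i+1}$ successively in these cones, and apply Lemma~\ref{degrees}.
\end{proof}

\section{The case of small Seshadri constant}

In this section we show that a divisor with unbalanced successive minima dominates a large multiple of an elementary class.

\begin{prop} \label{small}
There is a number $\theta = \theta(n) > 0$ such that every big divisor $L$ on $X$ satisfies one of the following:
\begin{enumerate}
\item \label{small.1} $\eps_n(L) \ge \theta \vol(L)^{1/n}$.
\item \label{small.2} $L - \theta \vol(L)^{1/n} K_\sF$ is pseudoeffective for some nontrivial algebraically integrable foliation $\sF$.
\end{enumerate}
\end{prop}

\begin{proof}
Define $\theta_1 = 1$ and $\theta_{i+1} = \theta_i^{\,i} / (2^{n+6} n^2 n!)$, and set $\theta = \theta_n$. If \ref{small.1} fails, then $\eps_n < \theta_n \eps_1$. Let $i \ge 1$ be minimal with $\eps_{i+1} < \theta_{i+1} \eps_1$, and set
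\[ \tau \coloneqq \frac{\eps_i^{\,i}}{2^{n+2}\, n!\, \eps_1^{\,i-1}}. \]
Since $\eps_i \ge \theta_i \eps_1$, we have
\begin{equation} \label{tau}
\eps_i \ge \tau \ge 16 n^2 \theta_{i+1} \eps_1 > 16 n^2 \eps_{i+1}.
\end{equation}
In particular, Lemma~\ref{gap} provides a foliation $\sF$. By \eqref{tau} we also have $\tau / 4n \ge \theta \vol(L)^{1/n}$. So it suffices to prove the following.

\begin{clai}
For every $\gamma \in \Mov(X)$ we have $L \cdot \gamma \ge \frac{\tau}{4n} K_\sF \cdot \gamma$.
\end{clai}

Write $\delta = K_\sF \cdot \gamma \ge 0$. The conormal sheaf $\sC \subset \Omega_X^{[1]}$ of $\sF$ has degree $-\delta$. Let $\sQ = \sC / \sA$ be its last Harder--Narasimhan quotient, where possibly $\sA = 0$, and set $\sB = \Omega_X^{[1]} / \sC$. Then
\begin{equation} \label{three}
\mu_{\max}(\sA) \le 0, \qquad \mu_{\max}(\sQ) \le -\delta / n, \qquad \mu_{\max}(\sB) \le \delta.
\end{equation}
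The first inequality is \ref{slopes.2}. The second holds since $\sQ$ is semistable of slope at most $\mu(\sC)$. For the third, apply \ref{slopes.2} to the preimage in $\Omega_X^{[1]}$ of a subsheaf of $\sB$.

Away from codimension two, $\sA \subset \sC \subset \Omega^1_X$ is a flag of subbundles. In an adapted local frame, each monomial has a multidegree $(a, b, c)$ with respect to $(\sA, \sQ, \sB)$. Ordering monomials lexicographically by $(b + c, c)$ gives an increasing filtration of $\Sym^j \Omega^1_X$ that does not depend on the frame. Intersect it with $\sG_j$. In this way $V \otimes \sO_X$ acquires a filtration whose graded pieces are subsheaves of
\[ \Sym^a \sA \otimes \Sym^b \sQ \otimes \Sym^c \sB \otimes \sO_X(mL). \]
Let $r_{abc}$ be their ranks. As $V \otimes \sO_X$ has degree zero, \ref{slopes.1} and \eqref{three} give
\begin{equation} \label{degree}
0 \le \sum_{a,b,c} r_{abc} \Big( m L \cdot \gamma - \frac{b \delta}{n} + c \delta \Big).
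\end{equation}

We estimate $b$ and $c$ at a very general point $x$. By Lemma~\ref{gap}, elements of $G$ have degree at most $2n \eps_{i+1} m$ along $\sF_x$. Hence $r_{abc} = 0$ unless $c \le 2n \eps_{i+1} m$.

Let $F' = \sA_x^\perp \supsetneq \sF_x$. The sum of the $r_{abc}$ with $b + c \le \tau m$ is the dimension of the space of those $g \in G$ that have degree at most $\tau m$ along $F'$. Extend $v_{i+1}, \dots, v_n$ by a vector $v_i \in F' \setminus \sF_x$, and then to a basis of $T_xX$. In the corresponding coordinates, the degree of such a $g$ in $z_j$ is at most $\eps_1 m$ for $j < i$, at most $\tau m$ for $j = i$, and at most $2 \eps_j m$ for $j > i$. By \ref{minima.1}, the dimension in question is therefore at most
\[ (1 + o(1))\, m^n\, 2^n \eps_1^{\,i-1} \tau \prod_{j > i} \eps_j \;\le\; (1 + o(1)) \frac{\vol(L)}{4\, n!}\, m^n \;\le\; \frac12 \dim V. \]
So the average of $b + c$ with weights $r_{abc}$ is at least $\tau m / 2$. Since $b/n - c \ge (b + c)/n - 2c$, the inequalities \eqref{degree} and \eqref{tau} yield
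\[ L \cdot \gamma \ge \Big( \frac{\tau}{2n} - 4n \eps_{i+1} \Big) \delta \ge \frac{\tau}{4n}\, \delta. \]
This proves the claim and the proposition.
\end{proof}

\section{The case of large Seshadri constant}

In this section we bound the second Chern number in terms of the last minimum.

\begin{prop} \label{large}
Let $L$ be a big divisor on $X$ such that $L - Z$ is not big for any prime divisor $Z$. If $\eps_n(L) \ge 32(n+1)5^n$, then
\[ \ct(L) \le 2^9 (n+1)^4\, \frac{\vol(L)}{\eps_n(L)^2}. \]
\end{prop}

We work on the minimal model $Y$ of Proposition~\ref{positive} and write $P = P(L)$. Fix a rational number $t$ with $\eps_n / 4 \le t < \eps_n / 2$, and set
\[ \ell = tm, \qquad N_j = \binom{n+j}{n}, \qquad N = N_{2\ell}. \]

\subsection{The Wronskian}

For $s < \eps_n$, a generic point $x$ is isolated in $\Bs_x(s)$. So every curve $C \subset X_L$ through $x$ has degree at least $s \operatorname{mult}_x C$. That is, the Seshadri constant of the ample model at $x$ is at least $\eps_n$. By \cite[Theorem~5.1.17]{Laz04}, there is an $N$-dimensional subspace $V' \subset \mathrm H^0(Y, mP)$ that maps isomorphically onto the $2\ell$-jets at $x$.

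\begin{lemm}[Most jets are generated in codimension one] \label{corank}
There is a closed subset $\Sigma \subset Y\sm$ of codimension at least two such that, for every $y \in Y\sm \setminus \Sigma$, the map from $V'$ to the $\ell$-jets at $y$ has corank at most $N / t$.
\end{lemm}

\begin{proof}
Let $W \ne 0$ be the determinant of the map from $V' \otimes \sO_{Y\sm}$ to the bundle of $2\ell$-jets of $mP$. Because $\omega_Y$ is trivial, $W$ is a section of $NmP$. If $\ord_Z W > Nm$ for a prime divisor $Z$, then $L - cZ$ is $\Q$-effective for some $c > 1$, and $L - Z$ is big. This is excluded. Hence
\[ \Sigma \coloneqq \{ y \in Y\sm : \ord_y W > Nm \} \]
has codimension at least two.

Fix $y \notin \Sigma$, and let $d_j$ be the corank of the map from $V'$ to the $j$-jets at $y$. This is a non-decreasing function of $j$. Choose a basis $\sigma_1, \dots, \sigma_N$ of $V'$ adapted to the filtration by $\ord_y$. Exactly $N - N_j + d_j$ of the $\sigma_i$ have order greater than $j$. Exactly $N - N_j$ of the multi-indices $a$ with $|a| \le 2\ell$ have $|a| > j$. Locally $W$ is a unit times $\det(\partial^a \sigma_i)$, so
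\[ Nm \ge \ord_y W \ge \sum_i \ord_y \sigma_i - \sum_{|a| \le 2\ell} |a| \ge \sum_{j=0}^{2\ell - 1} d_j \ge \ell\, d_\ell. \qedhere \]
\end{proof}

\subsection{Slopes of the cotangent bundle on curves}

The bundle of $\ell$-jets cannot detect instability of $\Omega^1_Y$, since its determinant depends only on $P$. We pass to a weighted quotient that does.

\begin{lemm} \label{curves}
Let $g \colon \Gamma \to Y\sm$ be a morphism from a smooth projective curve whose image is not contained in $\Sigma$. Then all Harder--Narasimhan slopes of $g^* \Omega^1_Y$ have absolute value at most $\frac{8(n+1)}{t} \deg g^*P$.
\end{lemm}

\begin{proof}
Let $\mu$ be the largest absolute value of a slope. We may assume $\mu > 0$. Let $\sA \subset g^* \Omega^1_Y$ be the part of positive slope, with rank $r$ and quotient $\sQ$. Since $\deg g^* \Omega^1_Y = 0$, we have $0 < r < n$ and $\deg \sA = -\deg \sQ \ge \mu$.

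Let $\sI$ be the ideal of the graph of $g$ in $\Gamma \times Y\sm$, so that $\sI / \sI^2 = g^* \Omega^1_Y$. Let $\sJ \subset \sI$ be the preimage of $\sA$, and set
\[ \sK \coloneqq \sum_{2a + b > \ell} \sJ^a \sI^b, \qquad \sE \coloneqq \mathrm{pr}_{1*} \big( \mathrm{pr}_2^* \sO_Y(mP) \otimes \sO / \sK \big). \]
Choose local generators $z_1, \dots, z_n$ of $\sI$ whose first $r$ members span $\sA$. Give these weight $2$ and the others weight $1$. Then $\sK$ is generated by the monomials of weight greater than $\ell$. Hence $\sE$ is a locally free quotient of the pulled-back bundle of $\ell$-jets. It has a filtration with graded pieces
\[ \Sym^a \sA \otimes \Sym^b \sQ \otimes g^* \sO_Y(mP), \qquad 2a + b \le \ell. \]
Its rank $R$ is at least $N_{\lfloor \ell/2 \rfloor} \ge 5^{-n} N$.

Among the monomials of weight at most $\ell$, the average exponent of a variable of weight $w$ is $\frac{\ell}{w(n+1)} + o(\ell)$. The error depends only on $n$ and $r$. So for $\ell$ large, independently of $\Gamma$,
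\begin{equation} \label{upper}
\frac{\deg \sE}{R} \le m \deg g^*P - \frac{\ell \mu}{4(n+1)}.
\end{equation}

On the other hand, the saturation in $\sE$ of the image of $V' \otimes \sO_\Gamma$ has non-negative degree. By Lemma~\ref{corank}, its corank is at most $N / t$. Since $P$ is nef, every graded piece above has minimal slope at least $-\ell \mu$, and then so does $\sE$. Therefore
\begin{equation} \label{lower}
\frac{\deg \sE}{R} \ge -\frac{N}{tR}\, \ell \mu \ge -\frac{5^n}{t}\, \ell \mu \ge -\frac{\ell \mu}{8(n+1)}.
\end{equation}
The lemma follows from \eqref{upper}, \eqref{lower} and $\ell = tm$.
\end{proof}

\subsection{Proof of Proposition~\ref{large}}

Let $S \subset Y$ be the intersection of $n - 2$ general members of a base point free multiple of $P$. Then $S$ is a smooth projective surface contained in $Y\sm$, and $S \cap \Sigma$ is finite. Set $\lambda = 8(n+1)/t$. By Lemma~\ref{curves}, the $\Q$-twisted bundle $\Omega^1_Y|_S \langle \lambda P \rangle$ is nef. Its Segre number $\mathrm c_1^2 - \ct$ is the top self-intersection of a nef class on the projectivization, so it is non-negative. Since $\mathrm c_1(\Omega^1_Y|_S) = 0$, this says
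\[ \ct(Y) \cdot P^{n-2} \le \binom{n+1}{2} \lambda^2 P^n. \]
Finally, $\lambda \le 32(n+1) / \eps_n$ and $P^n = \vol(L)$. \qed

\section{Proof of main results}

\subsection{Proof of Theorem~\ref{reverse}}

Define $v = v(n)$ by $\theta v^{1/n} = 32(n+1)5^n$. If $\vol(L) \le v$, the energy of $P(L)$ is bounded by Proposition~\ref{bounded}. So let $\vol(L) > v$. In case \ref{small.2}, the class $L - cK_\sF$ is pseudoeffective for some $c > 1$. Then $L - K_\sF$ is big, which contradicts indecomposability. Hence \ref{small.1} holds, and Proposition~\ref{large} gives $\en(P(L)) \le 2^9 (n+1)^4 \theta^{-2}$. \qed

\subsection{Proof of Theorem~\ref{cone}}

We first locate the indecomposable classes. Fix a very ample prime divisor $H$ on $X$.

\begin{lemm} \label{escape}
Let $(L_j)$ be a sequence of pairwise distinct indecomposable classes, and set $P_j = P(L_j)$. Then $\|P_j\| \to \infty$, and every accumulation point of $P_j / \|P_j\|$ lies in $\cN(X)$.
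\end{lemm}

\begin{proof}
Suppose that a subsequence of $(P_j)$ converges. Its limit is big, since $\vol(P_j) \ge v_0$. So there is an effective $\Q$-divisor $E$ such that $P_j - E$ is ample on $X$ for all large $j$ in the subsequence. The components of $N(L_j)$ are contracted by the map to the ample model of $P_j$, hence they lie in $\supp E$. Their coefficients are less than $1$ because $L_j$ is indecomposable. Thus infinitely many of the lattice points $L_j$ lie in a bounded set, which is absurd.

Now suppose that $P_j / \|P_j\| \to \alpha$ along a subsequence. If $\alpha$ were big, then $P_j - H$ and $L_j - H$ would be big for large $j$. So $\alpha$ is not big, and $\alpha \in \cN(X)$ by Theorem~\ref{reverse}.
\end{proof}

The accumulation points in Lemma~\ref{escape}, taken over all sequences, form a compact subset $\cN_0 \subset \cN(X)$. Choose an open ball $\cU \subset \mathrm N_1(X)_\R$ around $\gamma$ such that every element of its closure is positive on $\cN_0$. Let $\Phi$ be the set of indecomposable classes $L$ with $\xi \cdot L \le \xi \cdot H$ for some $\xi \in \cU \cap \Mov(X)$.

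\begin{clai} \label{finite}
The set $\Phi$ is finite. Every $\xi \in \cU \cap \Mov(X)$ attains its minimum over the big classes of $\Lambda$ at an element of $\Phi$.
\end{clai}

\begin{proof}
Otherwise there are distinct $L_j \in \Phi$ and classes $\xi_j \in \cU \cap \Mov(X)$ for which $0 \le \xi_j \cdot P(L_j) \le \xi_j \cdot L_j$ is bounded. By Lemma~\ref{escape}, a limit of the $\xi_j$ then vanishes at a point of $\cN_0$. This contradicts the choice of $\cU$, so $\Phi$ is finite.

Subtracting an elementary class lowers the degree with respect to $H$ by a positive integer, and it does not increase $\xi$. So every big class of $\Lambda$ can be reduced to an indecomposable one without increasing $\xi$. The second assertion follows.
\end{proof}

Choose $0 < r < 1$ such that the open ball of radius $r$ around each element of $\Phi$ consists of big classes. Let $\xi \in \cU$ be a boundary point of $\Mov(X)$. Then $\xi \cdot D = 0$ for some pseudoeffective class $D$ of norm one. By Dirichlet's approximation theorem, there is a lattice point
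\[ Z = sD + e, \qquad 1 \le s \le Q, \quad \|e\| < r/2, \]
where $Q$ depends only on $r$ and $\Lambda$. Note that $Z \ne 0$.

We claim that $\xi \cdot Z = 0$, or equivalently that $\xi \cdot e = 0$. Let $L \in \Phi$ minimize $\xi$. If $\xi \cdot e < 0$, then $L + Z$ is a big lattice point on which $\xi$ is smaller. If $\xi \cdot e > 0$, choose a second lattice point $Z' = s'D + e'$ with $s' \ge s$, $\|e'\| < r/2$ and $\xi \cdot e' < \xi \cdot e$. Then $L + Z' - Z$ is a big lattice point on which $\xi$ is smaller. Both cases are impossible.

There are only finitely many possibilities for $Z$. Hence, inside $\cU$, the boundary of $\Mov(X)$ is contained in finitely many rational hyperplanes. After shrinking $\cU$, we may assume that they all contain $\gamma$. Inside $\cU$, the cone $\Mov(X)$ is then a union of closed chambers of this arrangement. Being convex, it is rational polyhedral near~$\gamma$.

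Dually, the face $\gamma^\perp \cap \Psef(X)$ is rational polyhedral. Each of its extremal rays has the form $\R_{\ge 0} D = \xi^\perp \cap \Psef(X)$, with $D \in \Lambda$ and with $\xi \in \cU$ in the relative interior of the corresponding facet of $\Mov(X)$. Let $L \in \Phi$ minimize $\xi$. Then all the classes $L + jD$ with $j \ge 0$ minimize $\xi$ as well. By Claim~\ref{finite}, they cannot all be indecomposable. So $L + jD - E$ is big for some $j$ and some elementary class $E$. Minimality forces $\xi \cdot E = 0$. Thus $E$ spans the given ray. \qed

\subsection{Proof of Theorem~\ref{main}}

We may assume that $X$ has Picard number at least two. Since $\cN(X)$ is empty, Theorem~\ref{cone} applies to every nonzero $\gamma \in \Mov(X)$. By compactness, $\Mov(X)$ is rational polyhedral, and then so is $\Psef(X)$. This is~\ref{main.1}. Moreover, $\Psef(X)$ is spanned by finitely many elementary classes.

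Assume now that good minimal models exist in dimension $n$. By Lemma~\ref{effective}, $\Psef(X)$ is spanned by effective divisors $E_1, \dots, E_p$. The rest of the argument is standard. The pairs $(X, \sum a_i E_i)$ are klt for $a$ in a small rational cube $[0, \eps]^p$, and their log canonical divisors are $\sum a_i E_i$. By the geography of log models \cite{SC11} (see \cite{GLSW24} for a treatment under our hypothesis), the cube is a finite union of rational polytopes such that the pairs in each of them have a common weak log canonical model. On that model the rational divisors of the polytope are semiample, and they have the same section rings as on $X$.

The multigraded section ring of a rational polyhedral cone of semiample divisors is finitely generated \cite[Lemma~2.8]{HK00}. Finitely many such cones cover the effective cone of $X$. Hence the Cox ring of $X$ is finitely generated, and $X$ is a Mori dream space \cite[Proposition~2.9]{HK00}. \qed

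\subsection{Proof of Corollary~\ref{char}}

The implication ``\ref{char.1} $\Rightarrow$ \ref{char.2}'' is Theorem~\ref{main}.

For the converse, let $P_j \in \cM(X)$ converge to a nonzero class that is not big. It suffices to show that $\en(P_j) \to \infty$ along a subsequence. Since $X$ is a Mori dream space, we may assume that there are a single minimal model $Y$ and nonzero semiample divisors $D_1, \dots, D_p$ on $Y$ with
\[ P_j = \sum_i s_{ji} D_i, \qquad s_{j1} \ge \dots \ge s_{jp} \ge 0. \]
Let $q$ be the least index such that $D_1 + \dots + D_q$ is big, and write $s_j = s_{jq}$. Then $s_j > 0$ and $s_j \to 0$, while $s_{j1}$ is bounded away from zero. In particular $q \ge 2$.

The divisor $D = D_1 + \dots + D_{q-1}$ defines a fibration $f \colon Y \to B$. Let $b = \dim B$, and let $F$ be a general fibre, of dimension $d = n - b$. It has terminal singularities and trivial canonical sheaf, and $D_q|_F$ is nef and big. By hypothesis $F$ is not an elliptic curve, so $d \ge 2$. By the hypothesis and Theorem~\ref{known}, $\ct(F) \cdot (D_q|_F)^{d-2} > 0$.

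The divisors $D_i$ with $i < q$ descend to nef classes on $B$, and $D$ descends to an ample class. Set $A_j = \sum_{i < q} s_{ji} D_i$, and let $a_j$ be the top self-intersection of $A_j$ on $B$. Below, $c$ and $C$ denote positive constants independent of $j$. By \ref{known.1},
\[ \ct(Y) \cdot P_j^{n-2} \ge \ct(Y) \cdot A_j^b \cdot (s_j D_q)^{d-2} \ge c\, a_j s_j^{d-2}. \]

Next we bound the volume. Let $M = \sum_i D_i$, so that $A_j + s_j M - P_j$ is nef. For $k > b$ we have $A_j^k \cdot M^{n-k} = 0$. For $k \le b$, the cycle $f_*(M^{n-k})$ is dominated by a multiple of $D^{b-k}$. Since $A_j - s_j D$ is nef,
\[ A_j^k \cdot M^{n-k} \le C\, (A_j^k \cdot D^{b-k})_B \le C\, a_j s_j^{k-b}. \]
Hence $P_j^n \le C a_j s_j^d$. Combining the two estimates gives
\[ \en(P_j) \ge c\, (a_j / s_j^b)^{2/n}. \]
Finally $a_j \ge s_{j1} s_j^{b-1} (D_1 \cdot D^{b-1})_B \ge c\, s_j^{b-1}$, so the right-hand side tends to infinity. \qed

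\subsection{On the cone conjecture} \label{sec.conj}

We finish with the statement announced under ``Further problems''. Assume that for every $C$, the rays of the classes $P \in \cM(X)$ with $\en(P) \le C$ are contained in the $\Bir(X)$-translates of a compact subset of the projectivized big cone.

The group $\Bir(X)$ acts by isomorphisms in codimension one, so it permutes the indecomposable classes. If these formed infinitely many orbits, Theorem~\ref{reverse} would give distinct representatives $L_j$ for which $P(L_j) / \|P(L_j)\|$ converges to a big class. This contradicts Lemma~\ref{escape}.

Any other big class $L \in \Lambda$ is the midpoint of two distinct big lattice points $L \pm Z$. So the convex hull of the big lattice points has finitely many orbits of extreme points. By Looijenga's criterion \cite[Proposition~4.1 and Application~4.14]{Loo14}, this implies that $\Bir(X)$ has a rational polyhedral fundamental domain on the convex hull of the rational points of $\Psef(X)$.

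\end{document}
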